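\documentclass[oneside,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exam}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\parit}[1]{\medskip\noindent\textit{#1}}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\qeds}{\qed\par\medskip}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\pull}{pull}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\diam}{diam}
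\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Short}{Short}

\begin{document}
\title{Typical short maps and intrinsic isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I show that a compact length space admits an intrinsic isometry to Euclidean $d$-space exactly when it has a map there that keeps the lengths of rectifiable curves and it satisfies a bi-Lipschitz invariant bound on dimension.
In that case a typical short map is an intrinsic isometry.
As an application, Gromov's equidimensional version of Nash's theorem extends to compact Alexandrov and RCD spaces.
\end{abstract}

\section{Introduction}

A map is an \emph{intrinsic isometry} if the metric of its source can be recovered by measuring the images of fine chains; the definition is recalled in Section~\ref{prelim}.
Such a map is \emph{short} ($1$-Lipschitz).
It is also a \emph{weak path isometry}; that is, it keeps the length of every rectifiable curve.
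The latter property is much weaker, and much easier to verify.

Below, $\X$ is always a compact length space and $d\ge1$.
No generality is lost, since a compact space with an intrinsic isometry has a length metric \cite[2.1]{petrunin}.

Two known theorems are the point of departure.
The first is due to Akopyan \cite{akopyan}, after Zalgaller and Krat; see \cite[1.3]{petrunin}.
The second is the main theorem of Petrunin's paper \cite{petrunin}.

\begin{thm}\label{akopyan}
Every short map from a Euclidean polyhedron of dimension at most $d$ to $\EE^d$ is a uniform limit of piecewise linear intrinsic isometries.
\end{thm}

\begin{thm}\label{petrunin}
An intrinsic isometry $\X\to\EE^d$ exists precisely when $\X$ is \emph{pro-Euclidean of rank $\le d$}; that is, an inverse limit of Euclidean $d$-polyhedra with short bonding maps.
\end{thm}

Minemyer \cite{minemyer} showed that these spaces also have intrinsic isometric embeddings in $\EE^{2d+1}$.
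To use Theorem~\ref{petrunin} one has to build the inverse system, which is about as hard as building the map.
This can be done for Riemannian and sub-Riemannian manifolds; see \cite{gromov,petrunin,ledonne}.
For infinitesimally Euclidean metric measure spaces of Hausdorff dimension at most $d$, Oleinik \cite{oleinik} recently found maps to $\EE^d$ that almost keep the lengths of almost all curves, but these maps need not be continuous.

\parbf{Three conditions.}
A \emph{plan} is a Borel probability measure $\pi$ on the space of short curves $[0,1]\to\X$.
A set is \emph{null} if it has zero Lebesgue measure.
\begin{itemize}
\item $\X$ is \emph{Hilbertian} if there are short maps $F_n\colon\X\to\ell^2$ such that $\length(F_n\circ\gamma)\to\length\gamma$ for every rectifiable curve $\gamma$.
\item $\X$ \emph{has at most $d$ directions} if for every plan $\pi$ and every Lipschitz map $G\colon\X\to\EE^{d+1}$ there is a Borel map $\nu$ from $\X$ to the unit sphere such that $\nu(\gamma(t))\perp(G\circ\gamma)'(t)$ for $\pi\times dt$-almost all $(\gamma,t)$.
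\item $\X$ is \emph{$d$-thin} if there is $L$ such that every short map $\X\to\EE^{d+1}$ is a uniform limit of $L$-Lipschitz maps with null images.
\end{itemize}
The second condition is a form of the bound on the number of independent Alberti representations; compare \cite{schioppa,takac}.
The third is a Lipschitz version of the description of covering dimension by unstable values.
Both depend only on the bi-Lipschitz class of $\X$.

\begin{mainthm}\label{main}
For a compact length space $\X$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\X$ admits an intrinsic isometry to $\EE^d$.
\item Intrinsic isometries form a dense $G_\delta$ set in the space of short maps $\X\to\EE^d$.
\item $\X$ is $d$-thin and admits a weak path isometry to $\EE^d$.
\item $\X$ is $d$-thin, is Hilbertian, and has at most $d$ directions.
\end{enumerate}
\end{mainthm}

Part (b) extends the approximation property of Theorem~\ref{akopyan} to every space that has an intrinsic isometry at all.
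Part (d) has the following consequence: a Hilbertian space that is bi-Lipschitz to a pro-Euclidean space of rank $\le d$ is itself pro-Euclidean of rank $\le d$.
A bound on Hausdorff measure leaves only one condition to check.

\begin{thm}\label{hausdorff}
Suppose $\mathcal H^{d+1}(\X)=0$.
Then (a)--(d) hold if and only if $\X$ is Hilbertian.
\end{thm}

\begin{cor}\label{rcd}
Let $\X$ be a compact $d$-dimensional Alexandrov space with curvature bounded below, or more generally a compact $\mathrm{RCD}(K,N)$ space with $N<d+1$.
Then every short map $\X\to\EE^d$ is a uniform limit of intrinsic isometries.
In particular, $\X$ is an inverse limit of Euclidean $d$-polyhedra, and it has an intrinsic isometric embedding in $\EE^{2d+1}$.
\end{cor}

For Alexandrov spaces the target $\EE^d$ is the smallest possible, by \cite[1.1]{petrunin}.
The existence of isometric embeddings of RCD spaces in Euclidean space is mentioned as an open problem in \cite{AHPT}.
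The corollary provides them in the sense of lengths of curves.

\parbf{Non-examples.}
One would like to replace thinness in (c) by the bound $\dim\X\le d$ on covering dimension.
This is impossible, see Example~\ref{ex:thin}; the same example answers Question~5.1 of \cite{petrunin} in the negative.
Section~\ref{examples} also shows that none of the three conditions in (d) can be dropped.
Finally, Example~\ref{ex:bld} shows that Theorem~\ref{hausdorff} has no bi-Lipschitz version for general spaces, which disproves a conjecture of Le~Donne \cite{ledonne}.

\parbf{Borrowed ideas.}
Typical short maps were studied in \cite{KSS} for Riemannian manifolds and in \cite{bate,bate-takac,takac} for metric spaces.
The infimal convolutions in Lemmas~\ref{linear} and~\ref{integrate} are variants of the constructions in \cite{ACP,schioppa,bate}.
The spirals in Proposition~\ref{hilbert} are Nash's \cite{nash}.
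G\'asp\'ar \cite{gaspar} used proximal maps to solve Laczkovich's problem; Lemma~\ref{collapse} is a statement of the same kind, and I claim no novelty for it.

\section{Preliminaries}\label{prelim}

\parbf{Standard definitions.}
Distances are written as $|x-y|$, and $\|f\|$ is the uniform norm of a map.
The short maps $\X\to\EE^N$ form a complete metric space $\Short(\X,\EE^N)$.
For a compact set $Z\subset\X$, the function $G\mapsto\vol G(Z)$ is upper semicontinuous under uniform convergence.

\parbf{Defect.}
An \emph{$\eps$-chain} is a finite sequence of points with steps of size at most $\eps$.
Following \cite{petrunin}, let $\pull_{f,\eps}(x,y)$ be the infimum of $\sum|f(x_j)-f(x_{j-1})|$ over all $\eps$-chains from $x$ to $y$.
The map $f$ is an \emph{intrinsic isometry} if $\pull_{f,\eps}(x,y)\to|x-y|$ as $\eps\to0$, for all $x$ and $y$.
Set
\[\defect_\eps f=\sup_{x,y}\bigl(|x-y|-\pull_{f,\eps}(x,y)\bigr),
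\qquad
\defect f=\inf_{\eps>0}\defect_\eps f.\]
For short $f$ we have $\pull_{f,\eps}(x,y)\le|x-y|$.
By Dini's theorem, such an $f$ is an intrinsic isometry if and only if $\defect f=0$.

By compactness, every $\eps$-chain has a subchain with the same ends that is an $\eps$-chain with at most $m(\eps)$ steps; see \cite[2.3]{petrunin}.
Hence $\defect_\eps$ is continuous, and $\defect$ is upper semicontinuous, under uniform convergence.

\begin{lem}\label{compose}
Let $G\colon\X\to\EE^N$ be a short map with image in a connected polyhedron $\Pol\subset\EE^N$.
Give $\Pol$ its length metric, and let $\jmath\colon\Pol\to\EE^k$ be an intrinsic isometry.
Then $\jmath\circ G$ is short and $\defect(\jmath\circ G)\le\defect G$.
\end{lem}

\parit{Proof.}
Since $\X$ is a length space, $G$ is short as a map to $\Pol$.
Given $\eps,\delta>0$, choose $\eps'\le\eps$ with $\defect_{\eps'}\jmath<\delta/m(\eps)$.
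In an $\eps'$-chain of $\X$, select an $\eps$-subchain $(y_j)$ with at most $m(\eps)$ steps.
The part between $y_{j-1}$ and $y_j$ contributes at least $|G(y_j)-G(y_{j-1})|-\delta/m(\eps)$ to the sum for $\jmath\circ G$.
So $\pull_{\jmath\circ G,\eps'}\ge\pull_{G,\eps}-\delta$.
\qeds

\parbf{Curves and plans.}
For a Lipschitz map $f$ and a Lipschitz curve $\gamma$, write $\dot f=(f\circ\gamma)'$, and let $|\dot\gamma|$ be the speed.
An inequality holds \emph{along curves} if it holds for every Lipschitz curve at almost all times.
If $|\dot f|\le L|\dot\gamma|$ along curves, then $f$ is $L$-Lipschitz.

Given a plan $\pi$, we regard $\dot f$ as an element of $L^2=L^2(\pi\times dt)$.
A \emph{field} is a vector- or matrix-valued function on $\X$; it is always evaluated at $\gamma(t)$.
Three standard facts will be used.
\begin{itemize}
\item If $f=h$ on a Borel set $S$, then $\dot f=\dot h$ almost everywhere on $\{\gamma(t)\in S\}$.
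\item If $f_n\to f$ uniformly with bounded Lipschitz constants, then $\dot f_n\to\dot f$ weakly in $L^2$.
\item A Borel field with values in a compact convex set is an $L^2$-limit of continuous fields with values in the same set.
\end{itemize}

Let $\Gamma_T$ be the compact space of short curves $[0,T]\to\X$.
The next lemma follows from the theorems of Hahn--Banach and Riesz: separate the convex hull of the family from the open cone of positive functions.

\begin{lem}\label{minimax}
Suppose a family of continuous functions on $\Gamma_T$ contains, for every probability measure, a function with positive integral.
Then some convex combination of its members is positive everywhere.
\end{lem}

\parbf{Linearization.}
The \emph{mixture} of maps $F_1,\dots,F_k$ with weights $\lambda_j\ge0$, $\sum\lambda_j=1$, is the map $F=(\sqrt{\lambda_1}F_1,\dots,\sqrt{\lambda_k}F_k)$.
A \emph{contraction} is a linear map of norm at most $1$.
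For fields of contractions $B_j$ with a common target,
\begin{equation}\label{mix}
\sum\lambda_jB_j\dot F_j=B\dot F,
\end{equation}
where $B=(\sqrt{\lambda_1}B_1\ \cdots\ \sqrt{\lambda_k}B_k)$ is again a field of contractions.

Call a class $\F$ of short maps from $\X$ to Euclidean spaces \emph{ample} if it is closed under mixtures and
\[\sup_{F\in\F}\int\length(F\circ\gamma)\,d\pi=\int\length\gamma\,d\pi\]
for every $T$ and every probability measure $\pi$ on $\Gamma_T$.
If $\X$ is Hilbertian, then the class of all short maps to Euclidean spaces is ample; truncate $F_n$ and use dominated and monotone convergence.
The mixtures of copies of one weak path isometry $\X\to\EE^d$ also form an ample class.

\begin{lem}\label{linear}
Let $\F$ be ample, let $\pi$ be a plan, and let $f_0,\dots,f_m$ be short maps from $\X$ to Euclidean spaces.
Then $\sum_i\|\dot f_i-B_i\dot F\|_{L^2}$ can be made arbitrarily small by a choice of $F\in\F$ and continuous fields of contractions $B_i$.
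\end{lem}

\parit{Proof. Step 1.}
Fix $\sigma>0$.
We find $F\in\F$ and $r>0$ such that every short function $u$ is $\sigma$-close to a function $u'$ with
\begin{equation}\label{loc}
|u'(x)-u'(y)|\le|F(x)-F(y)|+\sigma|x-y|\qquad\text{if }|x-y|\le r.
\end{equation}

Let $T=\diam\X/\sigma$.
For $\gamma\in\Gamma_T$, let $\ell_{F,n}(\gamma)$ be the length of the polygon inscribed in $F\circ\gamma$ with $2^n$ equal time steps.
As $n\to\infty$ it increases to $\length(F\circ\gamma)$.
So Lemma~\ref{minimax} applies to the functions $\ell_{F,n}(\gamma)-|\gamma(0)-\gamma(T)|+\sigma/2$.
A convex combination of such functions is bounded above by a single one: take the mixture of the maps and the largest $n$.
Thus for some $F\in\F$ and $n$,
\[\ell_{F,n}(\gamma)>|\gamma(0)-\gamma(T)|-\sigma/2\qquad\text{for all }\gamma\in\Gamma_T.\]

Set $r=2^{-n-2}\sigma$, and define the \emph{cost} of an $r$-chain $x_0,\dots,x_k$ as
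\[\sum\bigl(|F(x_j)-F(x_{j-1})|+\sigma|x_j-x_{j-1}|\bigr).\]
The cost is at least $|x_0-x_k|-\sigma$.
This is clear if $\sum|x_j-x_{j-1}|>T$.
Otherwise join the points by geodesics to get $\gamma\in\Gamma_T$, and note that $\ell_{F,n}(\gamma)\le\sum|F(x_j)-F(x_{j-1})|+2^{n+1}r$.
Let $u'(x)$ be the infimum of $u(x_0)+\text{cost}$ over all $r$-chains ending at $x$.
Then $u-\sigma\le u'\le u$, and \eqref{loc} holds.

\parit{Step 2.}
Let $\mathcal K\subset L^2$ consist of the functions $\langle A,\dot F\rangle+\xi$, where $A$ is a Borel field, $|A|\le1$ and $|\xi|\le\sigma$.
This set is weakly compact.
It contains $\dot g_y$ for each function
\[g_y(x)=u'(y)+|F(x)-F(y)|+\sigma|x-y|.\]
Elements of $\mathcal K$ can be patched over Borel partitions of $\X$.
So $\mathcal K$ contains the derivatives of finite minima of the $g_y$, and, by weak closedness, those of arbitrary infima.
By \eqref{loc}, on any set $S$ of diameter at most $r$ we have $u'=\inf_{y\in S}g_y$.
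Patching once more gives $\dot u'\in\mathcal K$.

Now let $\sigma\to0$.
For any short functions $u_1,\dots,u_p$, the tuple $(\dot u_j)$ is a weak limit of tuples $(\langle A_j,\dot F\rangle)$ with $F\in\F$ and $|A_j|\le1$.
By \eqref{mix} these tuples form a convex set.
Hence $(\dot u_j)$ is also a strong limit of them.

\parit{Step 3.}
Fix a small $\tau>0$ and a finite $\tau$-net in the unit sphere of the target of each $f_i$.
Apply Step~2 to all the functions $\langle v,f_i\rangle$ with $v$ in the corresponding net.
We get $F$ and fields $A_{i,v}$ such that the function
\[e=\sum_{i,v}\bigl(\langle v,\dot f_i\rangle-\langle A_{i,v},\dot F\rangle\bigr)^2\]
has integral below $\tau^3$.
Let $\mathsf E_x$ denote the conditional expectation given $\gamma(t)=x$.
Then $\mathsf E_xe\le\tau^2$ outside a Borel set $Y\subset\X$ that $\gamma(t)$ visits with probability at most $\tau$.

Fix $i$ and $x\notin Y$.
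For any vector $v$, the quadratic function
\[J_v(b)=\mathsf E_x\bigl(\langle v,\dot f_i\rangle-\langle b,\dot F\rangle\bigr)^2+\tau|b|^2\]
has its minimum at $b=B^*v$, where
\[B=\mathsf E_x(\dot f_i\otimes\dot F)\,\bigl(\tau+\mathsf E_x(\dot F\otimes\dot F)\bigr)^{-1}.\]
Comparison with $b=A_{i,v}(x)$ shows that the seminorm $v\mapsto J_v(B^*v)^{1/2}$ is at most $\sqrt{\tau+\tau^2}$ on the net.
So it is at most $c\sqrt\tau$ on the whole sphere, where $c=\sqrt{1+\tau}/(1-\tau)$.
Therefore $B$ has norm at most $c$, and $\mathsf E_x|\dot f_i-B\dot F|^2\le kc^2\tau$, where $k$ is the dimension of the target of $f_i$.

Take $B_i=B/c$ outside $Y$ and $B_i=0$ on $Y$.
Since $|\dot f_i|,|\dot F|\le1$, the error tends to zero with $\tau$.
Finally, approximate each $B_i$ by a continuous field of contractions.
\qeds

A \emph{form} is an expression $\omega=B\,dF$, where $F$ is a Lipschitz map to a Euclidean space and $B$ is a continuous matrix field.
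Put $\dot\omega=B\dot F$ and $\int_\gamma\omega=\int\dot\omega\,dt$.
Forms with the same $\dot\omega$ along curves are identified.

\begin{lem}\label{integrate}
Let $f\colon\X\to\EE^k$ be Lipschitz, and let $\Omega$ be a convex set of $\EE^k$-valued forms.
Suppose $\inf_{\omega\in\Omega}\|\dot f-\dot\omega\|_{L^2}=0$ for every plan.
Then for any $\eta>0$ there are $\omega\in\Omega$ and a Lipschitz map $f'$ such that $\|f'-f\|\le\eta$ and $|\dot f'-\dot\omega|\le\eta|\dot\gamma|$ along curves.
\end{lem}

\parit{Proof.}
Let $\sigma=\eta/\sqrt k$ and $R_\omega(\gamma)=\int_\gamma(df-\omega)$.
The function $R_\omega$ is continuous on $\Gamma_1$.
Lemma~\ref{minimax}, applied to the functions $\sigma-|R_\omega|$, gives $\omega\in\Omega$ with $|R_\omega|<\sigma$ on $\Gamma_1$.
Cutting into pieces, we get $|R_\omega(\gamma)|\le\sigma(1+\length\gamma)$ for every Lipschitz curve.

Let $u$ and $\alpha$ be corresponding coordinates of $f$ and $\omega$.
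Set
\[u'(x)=\inf\Bigl\{u(y)+\int_\gamma\alpha+\sigma\length\gamma\Bigr\},\]
where the infimum is over all points $y$ and all Lipschitz curves $\gamma$ from $y$ to $x$.
Then $u-\sigma\le u'\le u$.
The increment of $u'$ along any curve is at most $\int_\gamma\alpha+\sigma\length\gamma$.
Reversing the curve gives the matching lower bound.
So $u'$ is Lipschitz and $|\dot u'-\dot\alpha|\le\sigma|\dot\gamma|$.
\qeds

\parbf{Collapsing null sets.}
I use Alexandrov's existence theorem \cite[1.6.2]{gutierrez}.
It says that for any finite Borel measure $\mu$ on an open ball there is a continuous convex function $w$ on the closed ball, zero on the boundary, such that $\vol\partial w(E)=\mu(E)$ for all Borel sets $E$.
Here $\partial w$ is the subdifferential.

\begin{lem}\label{collapse}
Let $K\subset\EE^N$ be compact and null, and let $\delta>0$.
There is a short map $\Pi\colon\EE^N\to\EE^N$ that moves points by at most $\delta$ and sends $K$ into a finite union of hyperplanes.
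\end{lem}

\parit{Proof.}
Let $K\subset U\subset B(0,R)$, where $U$ is open and has small volume.
Take $w$ on $\bar B(0,2R)$ for the measure $\mu(E)=3^N\vol(E\cap U)$.
The image of $\partial w$ contains a ball of radius $\|w\|/(4R)$, so $\|w\|\to0$ as $\vol U\to0$.
Thus we may assume that all subgradients of $w$ on $B(0,R)$ have norm at most $\delta$.

Say that a function $v$ is \emph{touched} at $x\in K$ if, for some $y$, the function $v(z)-\frac12|z-y|^2$ attains its maximum on $B(0,R)$ at $z=x$.
If $w$ were touched at $x$, it would lie between its tangent plane at $x$ and that plane plus $\frac12|z-x|^2$.
Then $\partial w(B(x,r))$ would lie in a ball of radius $2r$ for small $r$.
This contradicts the choice of $\mu$.

On $B(0,R)$, the function $w$ is a uniform limit of finite maxima
\[v(z)=\max_i\bigl(\langle p_i,z\rangle+c_i\bigr)\]
with distinct $p_i$ and $|p_i|\le\delta$.
If such a $v$ is touched at $x$, then $|x-y|\le\delta$.
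By compactness, one of these functions $v$ is touched at no point of $K$.
For this $v$ put
\[g(y)=\max_{z\in\EE^N}\bigl(v(z)-\tfrac12|z-y|^2\bigr)=\max_i\bigl(\langle p_i,y\rangle+c_i+\tfrac12|p_i|^2\bigr).\]

Let $\Pi(x)$ be the minimum point of $g(y)+\frac12|x-y|^2$.
Then $x-\Pi(x)\in\partial g(\Pi(x))$.
It follows that $|x-\Pi(x)|\le\delta$ and, by monotonicity of $\partial g$, that $\Pi$ is short.
Suppose $x\in K$ and only one index $i$ gives the maximum at $y=\Pi(x)$.
Then $x=y+p_i$, so $v(x)-\frac12|x-y|^2\ge g(y)$, and $v$ is touched at $x$.
Hence at every point of $\Pi(K)$ two of the affine functions defining $g$ coincide.
\qeds

\section{The proofs}\label{proofs}

We first get a map with small defect to a space of huge dimension, and then lower the dimension one unit at a time.

\begin{prop}\label{hilbert}
Let $\X$ be Hilbertian, $f\colon\X\to\EE^d$ short, and $\delta>0$.
Then for some $N$ there is a short map $G\colon\X\to\EE^d\times\EE^{N-d}$ with $\|G-(f,0)\|<\delta$ and $\defect G<\delta$.
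\end{prop}

\parit{Proof.}
Fix a small $\tau>0$.
Let $f_0=f$, and let $f_1,\dots,f_m$ be the distance functions from the points of a $\tau$-net.
Choose $\eta>0$ much smaller than $\tau^2/m$.
By Lemma~\ref{linear} and \eqref{mix}, Lemma~\ref{integrate} applies to the map $(f_0,\dots,f_m)$.
We get a short map $F$, continuous fields of contractions $B_i$, and maps $f_i'$ such that
\[\|f_i'-f_i\|\le\eta,\qquad|\dot f_i'-B_i\dot F|\le\eta|\dot\gamma|.\]
Each point $p$ has a neighborhood $U_p$ on which all the maps $E_i=f_i'-B_i(p)F$ are $2\eta$-Lipschitz.
Put
\[H_p=\Bigl(\sqrt{1-B_0(p)^*B_0(p)}\,F,\ \tfrac1\tau E_0,\ \dots,\ \tfrac1\tau E_m\Bigr).\]

Write $\Delta$ for the increment between two points $x$ and $y$, and let $q_p=|(\Delta f_0',\Delta H_p)|$.
If $\Delta f_0'$ is replaced by $B_0(p)\Delta F$, then the first two blocks of $(\Delta f_0',\Delta H_p)$ together have norm $|\Delta F|$.
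Also $|\Delta E_i|\le\tau q_p$.
Hence, for $x,y\in U_p$ and every $i$,
\begin{equation}\label{q}
q_p\le(1+\tau)|x-y|,\qquad
|\Delta f_i'|\le|\Delta F|+|\Delta E_i|\le(1+2\tau)q_p.
\end{equation}

Choose finitely many points $p$ and Lipschitz functions $\chi_p\ge0$ supported in $U_p$, with $\sum\chi_p^2=1$.
Let $n$ be the number of coordinates of $H_p$.
For large $\lambda$, let $H$ be the map with complex coordinates $\lambda^{-1}\chi_pe^{\mathrm i\lambda h}$, one for each $p$ and each coordinate $h$ of $H_p$.
Then $\|H\|\le\sqrt n/\lambda$ and
\[|\Delta H|^2=\frac n{\lambda^2}\sum_p(\Delta\chi_p)^2+\sum_p\chi_p(x)\chi_p(y)\sum_h\frac{|\Delta e^{\mathrm i\lambda h}|^2}{\lambda^2}.\]
Fix $\lambda$ so large that $\|H\|\le\tau$ and the first term is at most $\tau^2|x-y|^2$.
For sufficiently close $x$ and $y$ we have
\[1-\tau\le\sum_p\chi_p(x)\chi_p(y)\le1,\qquad
(1-\tau)|\Delta h|\le\lambda^{-1}|\Delta e^{\mathrm i\lambda h}|\le|\Delta h|.\]
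So for such points, \eqref{q} gives the following bounds for $G'=(f_0',H)$:
\[\frac{(1-\tau)^2}{1+2\tau}\,|\Delta f_i'|\le|\Delta G'|\le(1+2\tau)|x-y|.\]
The right inequality shows that $G=G'/(1+2\tau)$ is short.
Sum the left one along fine chains, and note that $\max_i|\Delta f_i'|\ge|x-y|-2\tau-2\eta$ for all $x,y$.
We see that $\defect G$ tends to zero with $\tau$, and so does $\|G-(f,0)\|$.
\qeds

Thinness gives null images at the price of a large Lipschitz constant.
The next lemma removes this price for maps that are nearly constant in one direction.
The large constant is paid only in tiny balls, where the map has been shrunk beforehand.
These balls are arranged to block all lines in the chosen direction, and everything else is collapsed along those lines.

\begin{lem}\label{flat}
Let $\X$ be $(N-1)$-thin.
For any $\eps\in(0,1)$ there is $\eta=\eta(\eps)\in(0,\eps)$ with the following property.

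Let $G\colon\X\to\EE^N$ be $2$-Lipschitz, $U\subset\X$ open, and $Z\subset U$ compact.
Suppose $|\langle\nu,\dot G\rangle|\le\eta|\dot\gamma|$ along curves in $U$, for a fixed unit vector $\nu$.
Then $G$ is a uniform limit of Lipschitz maps $G'$ such that $G'=G$ outside $U$, the set $G'(Z)$ is null, and along curves
\[|\dot G'-a\dot G|\le\eps|\dot\gamma|\qquad\text{for some }a=a(\gamma,t)\in[0,1].\]
\end{lem}

\parit{Proof.}
Write $\EE^N=\EE^{N-1}\times\RR$ with $\nu$ vertical.
Let $L$ be the constant of thinness, and fix $\tau>0$ with $(7+4L)\tau\le\eps/3$.
Since $\int_0^1ds/s$ diverges, there are $\rho\in(0,\frac14)$ and a smooth function $\alpha\colon[0,\infty)\to[\tau,1]$ such that
\[\alpha=\tau\text{ on }[0,\rho],\qquad\alpha=1\text{ on }[\tfrac12,\infty),\qquad|s\alpha'(s)|\le\tau.\]
Set $\rho'=\tau\rho/2$.
Let $(v_k)_{k\in\ZZ}$ be a sequence of period $p$ that runs through a $\rho'/2$-net of $[0,1]^{N-1}$.
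Put
\[\Lambda=\bigcup_k(\ZZ^{N-1}+v_k)\times\{k\}.\]
Distinct points of $\Lambda$ are at distance at least $1$.
Define three maps of $\EE^N$ to itself.

\begin{itemize}
\item Let $\Theta(z)=c+\alpha(|z-c|)(z-c)$ if $c\in\Lambda$ and $|z-c|\le\frac12$, and $\Theta(z)=z$ elsewhere.
At each point, $d\Theta$ is $\tau$-close to multiplication by a number $a\in[0,1]$.

\item Let $\theta(z)=(z-c)\min\{1,\,2\rho/|z-c|-1\}$ if $c\in\Lambda$ and $|z-c|\le2\rho$, and $\theta(z)=0$ elsewhere.
This map is short and bounded.

\item Take a smooth function $b\ge0$, periodic under $\ZZ^{N-1}\times p\ZZ$, that is positive within distance $\rho'/2$ of $\Lambda$ and zero at distance $\ge\rho'$ from $\Lambda$.
Its mean $\bar b(y)$ over the vertical line above any $y\in\EE^{N-1}$ is positive.
Let
\[\Psi(y,s)=\Bigl(y,\ \frac1{\bar b(y)}\int_0^sb(y,s')\,ds'\Bigr).\]
The map $\Psi-\mathrm{id}$ is smooth and periodic, so $\Psi$ is $M$-Lipschitz for some $M=M(\tau,N)$.
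Its Jacobian vanishes at distance $\ge\rho'$ from $\Lambda$, so the set of all such points has null image.
\end{itemize}

Choose $\eta=\eps/(12M+3)$, and let $D(y,s)=(y,s/\eta)$.
Take a Lipschitz function $\chi\colon\X\to[0,1]$, supported in $U$ and equal to $1$ on $Z$.
For small $r>0$ set
\[\Phi=r^{-1}D\circ G,\qquad W=r\tau\chi\cdot(\theta\circ\Phi).\]
In $U$ we have $r|\dot\Phi|\le3|\dot\gamma|$, so $W$ is $4\tau$-Lipschitz when $r$ is small.
By thinness there is a $4L\tau$-Lipschitz map $W'$ with null image and $\|W'-W\|\le r\rho'$.
Put
\[\Phi'=\Theta\circ\Phi+\frac{W'-W}r,\qquad
\tilde G=rD^{-1}\circ\Psi\circ\Phi',\qquad
G'=G+\chi\cdot(\tilde G-G).\]
Then $\|\tilde G-G\|=O(r)$ as $r\to0$.

Let $x\in Z$.
If $|\Phi(x)-c|\le\rho$ for some $c\in\Lambda$, then $\Phi'(x)=c+W'(x)/r$, and such points form a null set.
Otherwise $\Theta(\Phi(x))$ is at distance $\ge2\rho'$ from $\Lambda$, and $\Phi'(x)$ is at distance $\ge\rho'$.
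It follows that $\Psi(\Phi'(Z))$ is null, and so is $G'(Z)$.

In $U$ we have
\[|r\dot\Phi'-ar\dot\Phi|\le(3\tau+4\tau+4L\tau)|\dot\gamma|\le\tfrac\eps3|\dot\gamma|.\]
Since $D$ and $\Psi$ keep the horizontal coordinates, the horizontal part of $\dot{\tilde G}-a\dot G$ is at most $\frac\eps3|\dot\gamma|$.
Its vertical part is at most $(4M\eta+\eta)|\dot\gamma|=\frac\eps3|\dot\gamma|$.
Therefore
\[|\dot G'-(1-\chi+\chi a)\dot G|\le\bigl(\tfrac23\eps+O(r)\bigr)|\dot\gamma|,\]
and any sufficiently small $r$ will do.
\qeds

\begin{prop}\label{null}
Suppose $\X$ is $d$-thin and has at most $d$ directions.
Then for every $N>d$ the maps with null image are dense in $\Short(\X,\EE^N)$.
\end{prop}

\parit{Proof.}
Both assumptions remain true with $N-1$ in place of $d$; apply them to the first $d+1$ coordinates.
Fix a short map $G\colon\X\to\EE^N$ and $\eps\in(0,\frac13)$.
Let $s=2^{N^2}$, and define $\eps_s=\eps$ and $\eps_{k-1}=\eta(\eps_k)/5$ for $k=s,\dots,1$.

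\parit{Step 1.}
For any Lipschitz map $g\colon\X\to\EE^N$ and any plan, we have $\dot g=(1-\nu\otimes\nu)\dot g$ for a Borel unit field $\nu$.
So Lemma~\ref{integrate} applies to $g$ and the forms $(1-Q)\,dg$, where $Q$ runs over continuous fields of positive semidefinite matrices of trace $1$.
Note that $1-Q$ is a contraction and $0\le\det(1-Q)\le e^{-1}$.

Choose $n$ with $e^{-n}\le\eps_0^N$.
Starting from $G$, apply Lemma~\ref{integrate} in this way $n$ times in a row, each time with error $\eps_0/n$.
We obtain a map $G_0$ and a continuous field of contractions $B$ such that
\[\|G_0-G\|\le\eps_0,\qquad|\dot G_0-B\dot G|\le\eps_0|\dot\gamma|,\qquad|\det B|\le\eps_0^N.\]
In particular, for each $x$ there is a unit vector $\nu$ with $|B(x)^*\nu|\le\eps_0$.

Cover the set of matrices $B(\X)$ by finitely many slightly enlarged open cubes of a grid, each of diameter at most $\eps_0$.
By parity of coordinates, they split into $s$ families of disjoint cubes.
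Their preimages $U_j$ cover $\X$.
For each $j$ there is a unit vector $\nu_j$ such that
\[|\langle\nu_j,\dot G_0\rangle|\le3\eps_0|\dot\gamma|\qquad\text{along curves in }U_j.\]
Choose compact sets $Z_j\subset U_j$ that still cover $\X$.

\parit{Step 2.}
For $k=1,\dots,s$, get $G_k$ from $G_{k-1}$ by applying Lemma~\ref{flat}, with $\eps_k$, in all the sets $U_j$ of the $k$-th family.
These sets are disjoint, so the changes do not interact.
By induction,
\[|\dot G_k-a\dot G_0|\le(\eps_1+\dots+\eps_k)|\dot\gamma|\le2\eps_k|\dot\gamma|\qquad\text{with }a\in[0,1].\]
So $G_k$ is $(1+3\eps)$-Lipschitz, and $|\langle\nu_j,\dot G_k\rangle|\le5\eps_k|\dot\gamma|$ in $U_j$.
This is what the next application of the lemma requires.

Each set $Z_j$ gets a null image at some stage.
If the later changes are uniformly small enough, the volume of this image stays as small as we wish.
So we can arrange that $\|G_s-G\|\le2\eps$ and $\vol G_s(\X)<\eps$.
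Dividing by $1+3\eps$ makes the map short.
Thus for each $\delta>0$ the open set $\{G:\vol G(\X)<\delta\}$ is dense in $\Short(\X,\EE^N)$, and Baire's theorem finishes the proof.
\qeds

\begin{prop}\label{descent}
Suppose $\X$ is Hilbertian and, for every $N>d$, the maps with null image are dense in $\Short(\X,\EE^N)$.
Then (b) holds.
\end{prop}

\parit{Proof.}
By Baire's theorem it is enough to show that, for each $\delta>0$, the open set $\{\defect<\delta\}$ is dense in $\Short(\X,\EE^d)$.
Given $f$, Proposition~\ref{hilbert} provides a short map $G\colon\X\to\EE^N$ with $\defect G<\delta$ whose first $d$ coordinates are as close to $f$ as we wish.

Suppose $N>d$.
Perturb $G$ so that its image is null, and compose it with a map from Lemma~\ref{collapse}.
Both changes can be made so small that the inequality $\defect G<\delta$ survives.
Now the image lies in a connected polyhedron $\Pol\subset\EE^N$ of dimension $N-1$.
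By Theorem~\ref{akopyan}, the map $\Pol\to\EE^{N-1}$ that forgets the last coordinate can be approximated by an intrinsic isometry $\jmath$.
By Lemma~\ref{compose}, the map $\jmath\circ G\colon\X\to\EE^{N-1}$ is short and has defect below $\delta$.
The first $d$ coordinates have changed arbitrarily little.
Repeat until $N=d$.
\qeds

\parit{Proof of the main theorem (\ref{main}).}
Propositions~\ref{null} and~\ref{descent} give (d)$\Rightarrow$(b), and (b)$\Rightarrow$(a) is evident.

(a)$\Rightarrow$(c).
Let $\imath\colon\X\to\EE^d$ be an intrinsic isometry; only thinness needs a proof.
Given a short map $G\colon\X\to\EE^{d+1}$, replace each coordinate $u$ by
\[u_\eps(x)=\inf_y\bigl(u(y)+\pull_{\imath,\eps}(y,x)\bigr).\]
Then $\|u_\eps-u\|\le\defect_\eps\imath\to0$, and $|u_\eps(x)-u_\eps(y)|\le|\imath(x)-\imath(y)|$ whenever $|x-y|\le\eps$.
So the new map is $\sqrt{d+1}$-Lipschitz.
Its image is a finite union of Lipschitz images of subsets of $\EE^d$, hence null.

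(c)$\Rightarrow$(d).
Let $\imath\colon\X\to\EE^d$ be a weak path isometry.
It is short, so $\X$ is Hilbertian.
Fix a plan and a Lipschitz map $G\colon\X\to\EE^{d+1}$, which we may assume to be short.
Apply Lemma~\ref{linear} to the class of mixtures of copies of $\imath$.
It shows that $\dot G$ is an $L^2$-limit of functions $B\,\dot\imath$, where $B$ is a field of contractions $\EE^d\to\EE^{d+1}$.
By weak compactness, $\dot G=B\,\dot\imath$ for one Borel field $B$.
Take a Borel unit field $\nu$ orthogonal to the image of $B$.
\qeds

\parit{Proof of \ref{hausdorff}.}
For $N>d$, every short map $\X\to\EE^N$ has null image.
Apply Proposition~\ref{descent} and the main theorem.
\qeds

\parit{Proof of \ref{rcd}.}
A $d$-dimensional Alexandrov space is $\mathrm{RCD}(K,d)$ for some $K$ \cite{petrunin-LVS,zhang-zhu,GKO}.
An $\mathrm{RCD}(K,N)$ space has Hausdorff dimension at most $N$ \cite{sturm}.
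By Theorems~\ref{hausdorff} and~\ref{petrunin} and by \cite{minemyer}, it remains to show that $\X$ is Hilbertian.

We may assume $K<0$.
Let $\mathfrak m$ be the reference measure, $P_t$ the heat semigroup, and $p_t$ its kernel.
As in \cite{AHPT}, the maps to Hilbert space come from the heat kernel, but here we take its square root.
Three known estimates are needed.
\begin{enumerate}[(i)]
\item The map
\[F_t(x)=2\sqrt{(e^{2Kt}-1)/K}\cdot\sqrt{p_t(x,\cdot)}\]
from $\X$ to $L^2(\mathfrak m)$ is short.
This is the Hellinger--Wasserstein estimate of Luise and Savar\'e \cite{luise-savare}, applied to Dirac measures.
\item For a short function $u$ we have $P_t(u^2)-(P_tu)^2\le V_t:=2te^{-2Kt}$.
This is the local Poincar\'e inequality; see \cite{AGS}.
\item Let $d_z$ be the distance function from $z$.
Then $P_t(d_z^2)\le d_z^2+Ct$, where $C$ depends only on $K$, $N$ and $\diam\X$.
This follows from the Laplacian comparison \cite{gigli}.
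\end{enumerate}

Let $u$ be short, and put $\delta=|P_tu(y)-P_tu(x)|$.
Let $c$ be the mean of $P_tu(x)$ and $P_tu(y)$.
Write $\phi=\sqrt{p_t(x,\cdot)}$ and $\psi=\sqrt{p_t(y,\cdot)}$.
By the Cauchy--Schwarz inequality and (ii),
\begin{equation}\label{CR}
\delta=\Bigl|\int(u-c)(\phi+\psi)(\phi-\psi)\,d\mathfrak m\Bigr|\le\sqrt{4V_t+\delta^2}\cdot\|\phi-\psi\|_{L^2}.
\end{equation}

Let $\gamma$ be a unit-speed curve.
For almost every $s$ we have
\[|\gamma(s+s_1)-\gamma(s+s_2)|=|s_1-s_2|+o(|s_1|+|s_2|);\]
see \cite{kirchheim}.
Fix such an $s$ and numbers $a,R>0$.
Let $h=\sqrt t\to0$, and consider the points
\[z=\gamma(s-Rh),\quad x=\gamma(s),\quad y=\gamma(s+ah),\quad z'=\gamma(s+ah+Rh).\]
By (iii) and Jensen's inequality, $P_td_z\le d_z+Ct/(2d_z)$, and the same holds for $z'$.
Since $d_z+d_{z'}\ge|z-z'|$, we get
\[P_td_z(y)-P_td_z(x)\ge|z-z'|-P_td_{z'}(y)-P_td_z(x)\ge\bigl(a-C/R-o(1)\bigr)h.\]
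Use \eqref{CR} with $u=d_z$, and then let $R\to\infty$.
The factor in (i) is asymptotic to $\sqrt{8t}$, and $4V_t$ to $8t$.
Therefore
\[\liminf_{t\to0}\frac{|F_t(\gamma(s+ah))-F_t(\gamma(s))|}{ah}\ge\frac1{\sqrt{1+a^2/8}}.\]
The integral of this quotient over $s$ is at most $\length(F_t\circ\gamma)$.
By Fatou's lemma, and since $a>0$ is arbitrary, $\length(F_t\circ\gamma)\to\length\gamma$.
\qeds

\section{About the three conditions}\label{examples}

A square in a non-Euclidean normed plane is bi-Lipschitz to a Euclidean square, so it is $2$-thin and has at most two directions.
It has no intrinsic isometry to a Euclidean space \cite[1.7]{petrunin}.
So the Hilbertian condition cannot be dropped from (d).
For the other two conditions we need a way to produce length spaces.
A \emph{fragment} is a Lipschitz map defined on a compact subset of $\RR$.

\begin{lem}\label{arcs}
Let $\Z$ be a compact metric space, and let $f\colon\Z\to\EE^k$ be Lipschitz.
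Suppose there is $c>0$ such that $|\dot f|\ge c|\dot\gamma|$ almost everywhere on each fragment.
Then, by attaching countably many rectifiable arcs to a bi-Lipschitz copy of $\Z$, one can get a compact length space with a weak path isometry to $\EE^k$.
\end{lem}

\parit{Proof.}
Assume $\diam\Z\le1$, $f$ is short, and $c\le1$.
Choose nested finite $2^{-n}$-nets $N_n$.
For each $n\ge0$, attach an arc of length $4\cdot2^{-n}$ to every pair of points of $N_{n+1}$ at distance at most $4\cdot2^{-n}$.
The resulting space is compact and contains $\Z$ isometrically.
Any two of its points are joined by a curve of length comparable to their distance.

Extend $f$ to each arc as a polygonal path of unit speed.
Then $c|\dot\gamma|\le|\dot f|\le|\dot\gamma|$ along curves.
Define a new distance as the infimum of $\length(f\circ\gamma)$ over rectifiable curves with given ends.
It is a length metric, it is bi-Lipschitz to the old one, and it makes $f$ a weak path isometry.
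\qeds

\begin{exam}\label{ex:thin}
For every $d$ there is a compact length space of covering dimension $1$ that has a weak path isometry to $\RR$ but is not $d$-thin.
\end{exam}

This space is Hilbertian and has at most one direction, as in the proof of (c)$\Rightarrow$(d).
Yet it has no intrinsic isometry to $\EE^d$.

It is not even an inverse limit of Minkowski $d$-polyhedra, because all such limits are $d$-thin.
Indeed, if $\psi_n$ are the projections, then a short function $u$ is the uniform limit of the functions $\min_y\bigl(u(y)+|\psi_n(y)-\psi_n(x)|\bigr)$, and these are short functions of $\psi_n(x)$.
So the answer to \cite[Question 5.1]{petrunin} is negative.

\parit{Proof.}
Let $n=d+1$ and $d/n<\alpha<1$.
Remove from $[0,1]$ an open interval of length $g_i=4^{-i}/n$ around the $i$-th rational point, $i\ge1$.
Call the rest $C$.
Let $\Z$ be $C^n$ with the metric $|x-y|^\alpha$.

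Every fragment in $\Z$ has zero speed almost everywhere.
Indeed, let $s$ be a density point of its domain, and let $s+h$ lie in the domain.
These two parameters are joined in the domain by a monotone chain with steps $o(h)$.
So the Euclidean distance between their images is $o(|h|^{1/\alpha})$.
Hence Lemma~\ref{arcs} applies with $f=0$ and $k=1$.
The resulting space $\X$ has covering dimension $1$ by the countable sum theorem.

Suppose $\X$ is $d$-thin.
Extend the inclusion $\Z\to\EE^n$ to a Lipschitz map of $\X$, and approximate it by uniformly Lipschitz maps with null images.
On $C^n$, the approximations differ from the inclusion by uniformly $\alpha$-H\"older maps that tend to zero.
Extend these differences to the cube by McShane's formula and truncation.
We get uniformly $\alpha$-H\"older maps $G_j\colon[0,1]^n\to\EE^n$ that converge uniformly to the identity and have $G_j(C^n)$ null.
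By a degree argument, $\vol G_j([0,1]^n)\ge1-o(1)$.

The complement of $C^n$ in the cube is covered by slabs, $n$ of each width $g_i$.
Such a slab is covered by $O(g_i^{-d})$ cubes of side $g_i$.
So its image has volume $O(g_i^{n\alpha-d})$ uniformly in $j$, and this bound is summable in $i$.
For fixed $i$, the upper limit of this volume as $j\to\infty$ is at most $g_i$.
Therefore $1\le n\sum g_i=\frac13$, a contradiction.
\qeds

\begin{exam}\label{ex:directions}
There is a Hilbertian $1$-thin compact length space that has more than one direction.
\end{exam}

\parit{Proof.}
For $n\ge1$ let $k_n=10\cdot2^n$.
Put $r_1=1$ and $\rho_n=r_{n+1}=r_n/k_n$, and let $J=\mathrm{diag}(1,-1)$.
Let $\Z\subset\ell^\infty$ be the compact set of all sequences $(z,w_1,\kappa_1\rho_1,w_2,\kappa_2\rho_2,\dots)$ such that
\[z\in[0,1]^2,\qquad w_n\in[0,r_n]^2,\qquad\kappa_n=\pm1,\qquad w_n-\kappa_nJz\in\rho_n\ZZ^2.\]
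The functions $\kappa_n$ and $w_n-\kappa_nJz$ are locally constant.
The speed of a fragment in $\ell^\infty$ is almost everywhere the supremum of the speeds of its coordinates, so here it equals $|\dot z|_\infty$.
Thus Lemma~\ref{arcs} applies with $f=z$ and gives a Hilbertian space $\X$.

\parit{Thinness.}
Define $\Phi_n\colon\Z\to\ell^\infty$ as follows.
Replace $z$ by $z+w_n$, and $w_m$ by $w_m+\kappa_mJw_n$ for $m<n$.
Keep $\kappa_m\rho_m$ for $m<n$, and set all later coordinates to zero.
This map moves points by at most $r_n$.
It is $2$-Lipschitz, since $r_n\le\rho_m$ for $m<n$.

Up to finitely many choices of constants and signs, $\Phi_n$ is an affine function of $z+w_n$.
In turn, $z+w_n$ is a constant plus $(1+\kappa_nJ)z$, and this matrix has rank one.
So $\Phi_n(\Z)$ lies in finitely many lines.

Given a short map $G\colon\X\to\EE^2$, extend $G|_\Z$ to a Lipschitz map $\hat G$ on $\ell^\infty$.
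Extend the differences $\hat G\circ\Phi_n-G$ from $\Z$ to $\X$, keeping them uniformly Lipschitz and uniformly tending to zero, and add them to $G$.
The image of each resulting map lies in countably many rectifiable curves.
Hence $\X$ is $1$-thin.

\parit{Directions.}
For almost every $z$ there are $2k_n^2$ admissible pairs $(w_n,\kappa_n)$.
Define a probability measure $\mu$ on $\Z$ by choosing $z$ uniformly, and then choosing these pairs uniformly and independently.
For $e=1,2$ let $E_e$ be the set where $\rho_n\le w_n^e\le r_n-\rho_n$ for all $n$.
Then $\mu(E_e)\ge1-\sum2/k_n=\frac45$.

Choose $y\in[0,1]$ at random.
For each $n$, choose random integers $0\le j<2k_n$ and $0\le i<k_n$, all choices being uniform and independent.
Let $\zeta_n$ be the distance to $2r_n\ZZ$.
Over the line $z=(s,y)$ set
\[w_n^1=\zeta_n(s+j\rho_n),\qquad\kappa_n=\zeta_n'(s+j\rho_n),\]
and let $w_n^2$ be the admissible value in $(i\rho_n,(i+1)\rho_n)$.
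For random $s\in[0,1]$ the resulting point has law $\mu$.

Keep only those $s$ for which this point lies in $E_1$.
What remains is a short fragment with $\dot z=(1,0)$.
Indeed, two kept parameters with different $\kappa_n$ are at least $2\rho_n$ apart.
In the same way we get a random fragment with $\dot z=(0,1)$ that sweeps out $\mu|_{E_2}$.

Extend these fragments measurably to uniformly Lipschitz curves in $\X$, and cut the curves into short pieces to obtain a plan.
For a Lipschitz extension of $z$ to $\X$, the field $\nu$ would have to be orthogonal to both $(1,0)$ and $(0,1)$ at $\mu$-almost all points of $E_1\cap E_2$.
This is impossible.
\qeds

Le~Donne \cite[Section 2]{ledonne} conjectured that every compact length space of finite Hausdorff dimension embeds in a Euclidean space with bounded distortion of lengths of curves; see also \cite{oleinik}.
The last example refutes this.
The use of the parallelogram law in it is modeled on the diamond graph argument in \cite{lang-plaut}.

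\begin{exam}\label{ex:bld}
There is a compact length space of Hausdorff dimension $2$ with no Lipschitz map $f$ to $\ell^2$ such that $\length(f\circ\gamma)\ge\length\gamma$ for all rectifiable curves $\gamma$.
\end{exam}

\parit{Proof.}
Start with a unit segment $\X_0$, and call it \emph{marked}.
Get $\X_{n+1}$ from $\X_n$ by gluing a rectangle of height $h_n$, with the $\ell^\infty$-metric, along its bottom side to a marked segment.
In the new rectangle, mark all segments of slope $\pm1$ with rational ends.
Order the gluings so that every marked segment is eventually used.
Each $\X_n$ and each rectangle is isometrically embedded in all later spaces.
Let $\X$ be the completion of the union.

Choose $h_n\le h_{n-1}/2$ so small that $\X_n$ is covered by at most $h_n^{-2-1/n}$ balls of radius $h_n$, for $n\ge1$.
The concentric balls of radius $3h_n$ cover $\X$.
So $\X$ is compact and has Hausdorff dimension $2$.

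Suppose $f$ exists, and let $L$ be the supremum of its Lipschitz constants on marked segments.
Almost everywhere in each rectangle, $|\partial_1f\pm\partial_2f|\le L$ and $|\partial_2f|\ge1$.
By the parallelogram law, $|\partial_1f|^2\le L^2-1$.
So $f$ is $\sqrt{L^2-1}$-Lipschitz on the bottom side of every rectangle.
Every marked segment is such a side, hence $L^2\le L^2-1$, a contradiction.
\qeds

\section{Comments and open questions}

Proposition~\ref{hilbert} and Baire's theorem show that a typical short map from a Hilbertian space to $\ell^2$ is an intrinsic isometry.
So, for maps to $\ell^2$, a weak path isometry exists if and only if an intrinsic isometry does.

A space of Nagata dimension at most $d$ is $d$-thin.
Indeed, at each scale $r$ it has a partition of unity $\{\phi_i\}$ of multiplicity at most $d+1$, with Lipschitz constants $O(1/r)$ and supports of diameter $O(r)$ \cite{lang-schlichenmaier}.
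If $x_i$ is a point in the support of $\phi_i$, then $\sum\phi_i\cdot G(x_i)$ is the required approximation of $G$.
Thus (c) with Nagata dimension in place of thinness is sufficient, while with covering dimension it is not.

\begin{ques}
Does a compact length space of Nagata dimension $d$ have at most $d$ directions?
\end{ques}

By Example~\ref{ex:directions}, thinness alone cannot give a positive answer.

The heat kernel argument needs a lower curvature bound.
I do not know what happens for upper bounds.

\begin{ques}
Is every compact $\mathrm{CAT}(0)$ space Hilbertian?
\end{ques}

Noncompact spaces are not treated here, and Question~5.2 of \cite{petrunin}, about metrics on the disk, is not settled by these examples.

\end{document}
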